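\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{theoa}{Theorem}
\renewcommand{\thetheoa}{\Alph{theoa}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\Fr}{\mathcal{F}}
\newcommand{\Mr}{\mathcal{M}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Cr}{\mathcal{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dr}{\partial}
\newcommand{\cc}{\mathsf{c}}

\title[New components of the center variety]{New irreducible components of the center variety from flat connections over the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

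\begin{abstract}
We associate irreducible components of the center variety of plane foliations with logarithmic flat connections of rank two over $\PP^2$. Restrict the Riccati foliation of such a connection to a general section of large degree. Under mild assumptions, every deformation of the resulting foliation that preserves a single center comes from deforming the connection and the section. Girand's dihedral connections yield in this way explicit components of dimension $d^2/4+9$ in large even degree $d$. A connection attached to the icosahedron yields, in every large degree, a component whose very general member has no Liouvillian first integral and is not a pull--back. Hence the two classical mechanisms for centers do not account for all the components.
\end{abstract}

\maketitle

\section{Introduction}

This section presents our results. They turn flat connections over the complex projective plane into irreducible components of the center variety, and they show that some components are of neither of the two expected types.

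\subsection{The center variety}

A foliation of degree $d$ on $\PP^2$ is given by a section $\omega$ of $\Omega^1(d+2)$, up to a scalar. A singular point $p$ is a \emph{Morse center} if there is a holomorphic first integral near $p$ with a nondegenerate critical point at $p$. Among the pairs $(\omega,p)$ where $p$ is a nondegenerate singular point, those for which $p$ is a Morse center form a Zariski closed subset $\Mr_d$, cut out by the Lyapunov quantities. We call $\Mr_d$ the \emph{center variety}. The center is marked, as in the classical normalisation which puts it at the origin; see Remark \ref{rem:unmarked} for the unmarked variant.

Describing the irreducible components of $\Mr_d$ is the modern form of Poincaré's center problem \cite{LN,Gav}. The answer is known for $d=2$ \cite{Dul,CLN}, and many components are known for cubic vector fields \cite{Zol,Bot}. In arbitrary degree, the families that have been proved to be components (in the projective or in the affine setting) are, to our knowledge, the following: Hamiltonian foliations \cite{Il}, pencils \cite{Mov1}, logarithmic foliations \cite{Mov2,GM} and pull--backs \cite{Zare}.

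Each of these either has a Liouvillian first integral or is a pull--back. This agrees with a conjecture going back to Żołądek \cite{Zol,LZ,CS,GL}, which predicts that every center is Liouvillian integrable or algebraically reversible. In its weakest form the conjecture asks this only of the very general member of each component. We show that even this form is false.

Throughout, \emph{general} means outside a proper algebraic subset, and \emph{very general} means outside a countable union of such subsets.

\subsection{Main result}

Our starting point is Girand's paper \cite{Gir}. It constructs flat connections over $\PP^2$ that do not factor through a curve, and obtains plane foliations by restricting their Riccati forms to a constant section. We use the same restriction, but with sections of large degree.

Let $\mathsf R$ be the Euler vector field of $\CC^3$. The degree of a homogeneous one--form counts the differentials, so that $\dd x$ has degree one.

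\begin{defi}
A \emph{logarithmic Riccati form of type $(N,m)$}, with $N\geq1$ and $m\geq0$, is an integrable one--form
\[
\nabla=\Delta\,\dd z+\alpha z^2+\beta z+\gamma
\]
on $\CC^3\times\CC$ which annihilates $\mathsf R+mz\dr_z$. Here $\Delta\neq0$ is a homogeneous polynomial of degree $N$, and $\alpha,\beta,\gamma$ are homogeneous polynomial one--forms of degrees $N-m$, $N$, $N+m$. We require that $\Delta$ divide $\dd\Delta\wedge\alpha$, $\dd\Delta\wedge\beta$ and $\dd\Delta\wedge\gamma$. These forms make up an algebraic variety $\Rr_{N,m}$.
\end{defi}

Such a form is a flat connection on the projectivisation of $\Or(m)\oplus\Or$, with logarithmic poles on $D=(\Delta=0)$. Its monodromy is a morphism $\rho:\pi_1(\PP^2-D)\to PGL_2(\CC)$. Along each component of $D$, the residue is a traceless matrix with constant eigenvalues $\pm\theta/2$. We call $\theta$ the \emph{exponent}.

\begin{defi}
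We say that $\nabla$ is \emph{admissible} if:
\begin{enumerate}
\item[(A1)] $\Delta$ is squarefree, and along each component of $D$ the residue is not identically zero and $\theta\neq\pm1$;
\item[(A2)] the monodromy fixes no nonzero vector of $\mathfrak{sl}_2(\CC)$;
\item[(A3)] there is no singular point of $D$ at which $\alpha$, $\beta$ and $\gamma$ all vanish to order two.
\end{enumerate}
\end{defi}

Let $H_k$ be the space of pairs $s=(f,g)$ of homogeneous polynomials of degrees $k+m$ and $k$. Restricting $\nabla$ to the section $z=f/g$ gives
\[
\omega_{\nabla,s}=\Delta\,(g\,\dd f-f\,\dd g)+\alpha f^2+\beta fg+\gamma g^2,
\]
which defines a foliation of degree $d=2k+m+N-2$. For an irreducible subvariety $\Cr\subset\Rr_{N,m}$, let $W_k(\Cr)\subset\Mr_d$ be the closure of the set of pairs $(\omega_{\nabla,s},p)$, where $\nabla\in\Cr$, $s\in H_k$, and $p$ is a Morse center outside the polar curve of $\nabla$.

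\begin{theoa}\label{TheoA}
\begin{enumerate}
\item[(i)] Let $\nabla$ be admissible, let $k$ be large enough, let $s\in H_k$ be general, and let $p\notin D$ be a Morse center of $\omega_{\nabla,s}$. Every holomorphic germ of curve $(\omega_t,p_t)$ in $\Mr_d$ through $(\omega_{\nabla,s},p)$ has the form $\omega_t=\omega_{\nabla_t,s_t}$, where $\nabla_t\in\Rr_{N,m}$ and $s_t\in H_k$ are holomorphic deformations of $\nabla$ and $s$.
\item[(ii)] Let $\Cr$ be an irreducible component of $\Rr_{N,m}$ containing an admissible form. Then $W_k(\Cr)$ is an irreducible component of $\Mr_d$ for all large $k$.
\end{enumerate}
\end{theoa}

The proofs in \cite{Il,Mov1,Mov2,Zare} rest on the global Picard--Lefschetz theory of a fibration. Our foliations are not close to any evident fibration, so we use vanishing cycles only locally, and spread the information by moving $s$. This shows that all centers and all radial points persist. The connection is then recovered from the negativity of the conormal bundle.

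\subsection{Dihedral components}

Following \cite{Gir}, consider the two--fold covering $(u_0,u_1)\mapsto(x,y)=(u_0+u_1,u_0u_1)$ of $\PP^2$ by $\PP^1\times\PP^1$. Put $\delta=u_0-u_1$ and fix distinct $a_1,a_2,a_3\in\CC$.

\begin{theoa}\label{TheoB}
Let $d=2k+4$ be large enough. Consider the foliations which, in suitable projective coordinates, have a first integral
\[
\frac{f-\delta g}{f+\delta g}\;\prod_{i=1}^3\left(\frac{u_0-a_i}{u_1-a_i}\right)^{\lambda_i},\qquad \lambda_1+\lambda_2+\lambda_3=0,
\]
where $f,g\in\CC[x,y]$ have degrees at most $k+1$ and $k$. Mark the general such foliation at one of its Morse centers. The closure of this family is an irreducible component of $\Mr_d$, of dimension $d^2/4+9$.
\end{theoa}

\subsection{Components of a third kind}

An \emph{algebraic symmetry} of a foliation $\Fr$ is an irreducible surface $Y\subset\PP^2\times\PP^2$, distinct from the diagonal and dominating both factors, on which the two pull--backs of $\Fr$ coincide. A foliation has such a symmetry if it is the pull--back of a foliation on a surface by a rational map of degree at least two. It also has one if it is reversed by a germ of algebraic involution.

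\begin{theoa}\label{TheoC}
For every large enough $d$, the variety $\Mr_d$ has an irreducible component whose very general member $(\Fr,p)$ has the following properties:
\begin{enumerate}
\item[(i)] $\Fr$ has no Liouvillian first integral;
\item[(ii)] $\Fr$ has no algebraic symmetry;
\item[(iii)] no invariant algebraic curve passes through $p$.
\end{enumerate}
\end{theoa}

\begin{rema}
These centers are not algebraically reducible in the sense of \cite{CS,GL} either. Suppose that $\Fr$ is, near $p$, the pull--back of a nonsingular foliation by an algebraic holomorphic germ $\Phi$. Then $\Phi$ is not invertible. If $\Phi$ is finite, its degree is at least two, against (ii). Otherwise it contracts an invariant algebraic curve through $p$, against (iii).
\end{rema}

The connection behind Theorem \ref{TheoC} is not new. It is the transverse structure of a Hilbert modular foliation of Mendes and Pereira \cite{MP}. It is written out in \cite{CLLPT}, where it is used to build a foliation on $\PP^3$ that does not come from a surface; see also \cite{Cou}. We verify all the properties we need directly.

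\begin{rema}
We do not classify the components of $\Mr_d$, and we make no attempt to estimate the degree from which our results hold.
\end{rema}

\section{Proof of Theorem \ref{TheoA}}

In this section $\nabla$ is a fixed admissible form, $U=\PP^2-D$, and $k$ is large. In particular, elements of $H_k$ have arbitrary jets of order three at any three points. We write $\omega_s$ for $\omega_{\nabla,s}$ and $\Fr_s$ for its foliation.

\subsection{General sections}

Locally, $\nabla$ is the projectivisation of a traceless flat connection, denoted by the same letter, and $\omega_s$ is a unit multiple of $\Delta\det(s,\nabla s)$. Near a point of $U$, the ratio $h$ of the components of $s$ in a horizontal frame is a first integral of $\Fr_s$. It is well defined up to a homography.

Near a smooth point of $D=(y=0)$, write $\nabla=\dd+R\,\dd y/y+M\,\dd x$. Up to a unit,
\begin{equation}\label{eq:ab}
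\omega_s=a\,\dd y+y\,b\,\dd x,\qquad a|_{y=0}=\det(s,Rs),\qquad b=\det(s,\dr_xs+Ms).
\end{equation}
The variational equation along the leaf $D$ is $w'=\varrho w$, where $\varrho=-(b/a)|_{y=0}$.

\begin{lemm}\label{lem:gen}
A general $s\in H_k$ has the following properties.
\begin{enumerate}
\item[(a)] The singular points of $\Fr_s$ in $U$ are Morse centers, of which there is at least one, and the $k(k+m)$ zeros of $s$. The latter are radial: the linear part there is a nonzero scalar.
\item[(b)] The singular points on $D$ are isolated and have nonzero linear part. The sum $\mu$ of their Milnor numbers is $O(k)$.
\item[(c)] Each component of $D$ contains a singular point $x=0$ of $\Fr_s$, smooth on $D$, at which $b\neq0$ and the following holds. For every integer $j\geq1$, no nonzero solution of $w'=j\varrho w$ is a root of a monic polynomial over $\CC\{x\}$.
\item[(d)] Every irreducible invariant curve of degree at most $k-2$ lies in $D$.
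\end{enumerate}
\end{lemm}

\begin{proof}
(a) A singular point in $U$ is a zero of $s$ or a critical point of $h$. Both conditions have codimension two on jets, and degeneracy adds one more. So for general $s$ the zeros are simple and lie in $U$, and the critical points are nondegenerate. Prescribing a $2$--jet gives an open set of sections having a Morse center.

(b) At a smooth point of $D$ where $R\neq0$, the equations $a=b=0$ have codimension two on jets. At the finitely many points where $R=0$, the equation $b=0$ has codimension one. Hence $b\neq0$ at all singular points of $\Fr_s$ in the smooth part of $D$. At such a point the linear part is nonzero, and the Milnor number is the order of $a|_D$. These orders add up to at most $N(d+1)$.

At the singular points of $D$, the linear part is nonzero by (A3). The Milnor numbers there are finite, and they are bounded independently of $k$. This follows from semicontinuity, since $\omega_{\ell s}=\ell^2\omega_s$ for a linear form $\ell$.

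(c) Take a point where $R\neq0$, and a frame in which $M=0$ along $D$. By flatness, $R$ is constant along $D$ in this frame. Let $s=(z(x),1)$ along $D$, where $z$ has a simple zero and $(0,1)$ is an eigenvector of $R$. If $\theta\neq0$, then $\varrho=\mp z'/(\theta z)$, the sign depending on the eigenvector. We choose the eigenvector so that the residue of $\varrho$ is not a positive real number. If $\theta=0$, then $\varrho$ is a nonzero multiple of $z'/z^2$, and has a double pole. In both cases $\exp\int j\varrho$ is not integral over $\CC\{x\}$. The existence of such a point is a constructible condition on $s$ which holds on a nonempty open set, so it holds for general $s$.

(d) Let $C\not\subset D$ be irreducible of degree $e\leq k-2$. If $C$ is invariant, then along a small arc of $C$ the section $s$ lies in a horizontal line. These lines depend on one parameter, and each imposes at least $h^0(\Or_C(k))=e(2k+3-e)/2$ linear conditions on $s$. Curves of degree $e$ depend on $e(e+3)/2$ parameters. The total codimension is at least $e(k-e)-1>0$.
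\end{proof}

\subsection{Persistence of centers}

Let $\Fr$ be a foliation with a meromorphic first integral on some open set, and let $\cc$ be a loop in a leaf. Following the leaves of a nearby foliation $\Fr'$ along $\cc$ defines a holomorphic return map $P_\cc$ on a fixed transversal disc. Products of loops give compositions of return maps. We use two more facts, valid once $\Fr'$ is close enough to $\Fr$.

\begin{enumerate}
\item[(R1)] If $\cc$ and $\cc'$ are joined by a continuous family of loops, each lying in a leaf of $\Fr$, then $P_\cc=\mathrm{id}$ if and only if $P_{\cc'}=\mathrm{id}$. Indeed, the return maps of neighbouring loops are conjugate on a smaller disc, and the identity principle applies.
\item[(R2)] If $\cc$ is the vanishing cycle of a Morse center $p$ of $\Fr$, then $P_\cc=\mathrm{id}$ if and only if $\Fr'$ has a Morse center near $p$. Indeed, by (R1) we may push $\cc$ into a separatrix. A nondegenerate singular point with eigenvalue ratio close to $-1$ is a Morse center exactly when the holonomy of a separatrix is trivial \cite{MM}.
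\end{enumerate}

\begin{prop}\label{prop:centers}
Let $s$ be general and let $p,p'\in U$ be Morse centers of $\Fr_s$. Every foliation close enough to $\Fr_s$ that has a Morse center near $p$ also has one near $p'$.
\end{prop}

\begin{proof}
Let $I$ be the variety of triples $(s,p,p')$ where $p\neq p'$ are nondegenerate critical points of $h$. It fibres over pairs of distinct points of $U$. The conditions $s(p)\neq0$ and $\dd h(p)=0$ define a smooth irreducible set of jets, so $I$ is irreducible, of dimension $\dim H_k$.

Among the triples $(\omega,p,p')$ with two nondegenerate singular points, consider those where $p$ is a center and $p'$ is not. This set is constructible, so its closure is algebraic. The proposition says that $(\omega_s,p,p')$ lies outside this closure. A proper closed subset of $I$ does not dominate $H_k$, so it is enough to check the claim at one point of $I$.

Choose $s_0$ such that $h$ has a singularity of type $A_2$ at some point, and perturb it to $s$ so that this singularity splits into two Morse points $p,p'$. In a local Milnor fibre, the vanishing cycles $\cc,\cc'$ meet transversally at one point. By the Picard--Lefschetz formula, transporting $\cc$ around the critical value of $p'$ gives a loop homotopic to $\cc\,\cc'^{\pm1}$. If $P_\cc=\mathrm{id}$, then (R1) gives $P_{\cc\cc'^{\pm1}}=\mathrm{id}$, hence $P_{\cc'}=\mathrm{id}$. We conclude by (R2).
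\end{proof}

\subsection{Persistence of radial points}

The next statement is the only place where we use (A2).

\begin{prop}\label{prop:radial}
Let $s$ be general and let $p\in U$ be a Morse center of $\Fr_s$. If a foliation close enough to $\Fr_s$ has a Morse center near $p$, then its singular points near the zeros of $s$ are radial.
\end{prop}

\begin{proof}
\emph{Limit directions.} Let $\mathcal Y$ be the variety of quadruples $(\omega,p,r_1,r_2)$, where $p$ is a Morse center and $r_1\neq r_2$ are nondegenerate singular points with nonzero trace. Normalise the linear part at $r_i$ as $\mathrm{Id}+L_i$, with $L_i\in\mathfrak{sl}(T_{r_i}\PP^2)$. Let $\Gamma$ be the closure of the graph of $[L_1:L_2]$ in the projective bundle $\PP(\mathfrak{sl}(T_{r_1})\oplus\mathfrak{sl}(T_{r_2}))$ over $\mathcal Y$. The image of $\Gamma$ in $\mathcal Y$ is the closure of the locus $(L_1,L_2)\neq0$.

Let $I$ be the variety of quadruples $\eta=(s,p,r_1,r_2)$, where $p\in U$ is a Morse center and $r_1\neq r_2$ are simple zeros of $s$ in $U$. As above, $I$ is smooth and irreducible, of dimension $\dim H_k$, and it maps to $\mathcal Y$. We must show that the fibre $\Gamma_\eta$ is empty for general $\eta\in I$.

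Suppose not. The differential of $s$ identifies $\mathfrak{sl}(T_{r_i})$ with the fibre at $r_i$ of the adjoint bundle of $\nabla$. Over a dense Zariski open set $I^\circ\subset I$, the linear spans $\Xi_\eta$ of the sets $\Gamma_\eta$ form an algebraic vector bundle of positive rank. We claim that, for $\eta$ in some nonempty open set,
\begin{equation}\label{eq:xi}
\xi_1=\xi_2\quad\text{for all }(\xi_1,\xi_2)\in\Xi_\eta ,
\end{equation}
where the two fibres are compared by parallel transport along a short path.

Granting this, we continue \eqref{eq:xi} analytically along loops in $I^\circ$. The variety $I$ fibres with connected fibres over the pairs of distinct points of $U$, so $\pi_1(I^\circ)\to\pi_1(U)\times\pi_1(U)$ is onto. Thus $\xi_1$ is fixed by the monodromy. By (A2) we get $\xi_1=\xi_2=0$, a contradiction.

\emph{A local model.} Consider the foliation with first integral $(XY+1)/(X+Y)$. It has centers $p_\pm=\pm(1,1)$ and radial points $r_\pm=\pm(1,-1)$. Its level set of value $c$ is $(X-c)(Y-c)=c^2-1$.

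For $0\leq c\leq1$, the circle $|X-\frac12|=1$ defines a loop in this level set. For $c=1$ the loop lies in the separatrix $Y=1$ and surrounds $p_+$. Likewise, for $-1\leq c\leq0$ the circle $|X+\frac12|=1$ gives a family of loops ending around $p_-$.

The leaf $c=0$ is the $X$--line minus $\{0,1,-1\}$. Base the two circles at $X=i\sqrt3/2$. Up to the order of the factors, they are homotopic to $\mathsf a\,\mathsf b_+$ and $\mathsf a\,\mathsf b_-$, where $\mathsf a$ surrounds $0$ and $\mathsf b_\pm$ surrounds $r_\pm$. By (R1) and (R2), every nearby foliation with Morse centers near both $p_+$ and $p_-$ satisfies
\begin{equation}\label{eq:b}
P_{\mathsf b_+}=P_{\mathsf a}^{-1}=P_{\mathsf b_-}.
\end{equation}

\emph{Proof of \eqref{eq:xi}.} In a horizontal frame near a point of $U$, choose $s_0=(xy,x+y)+O(3)$ and $s_1$ with value $(1,0)$ at the origin. In the coordinates $(X,Y)=(x,y)/\varepsilon$, the foliation of $s_0+\varepsilon^2s_1$ converges to the model on compact sets as $\varepsilon\to0$. Fix a small $\varepsilon$, take $s$ general and close to this section, and let $\eta=(s,p_+,r_+,r_-)$.

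By curve selection, any point $[\xi_1:\xi_2]$ of $\Gamma_\eta$ comes from an arc in $\mathcal Y$ along which $L_i=t^\nu\xi_i+O(t^{\nu+1})$, with $\nu\geq1$. By Proposition \ref{prop:centers}, both centers persist along the arc, so \eqref{eq:b} holds.

Eigenvalues close to $(1,1)$ lie in the Poincaré domain and have no resonance of order at least two. The singular point near $r_i$ is therefore linearisable, holomorphically in $t$. For the linear field $\mathrm{Id}+L_i$, the return map around the origin acts on slopes by $\mathrm{id}+2\pi i\,L_i+O(|L_i|^2)$, where $L_i$ is viewed as a vector field on $\PP^1$. At $t=0$, the differential of $s$ identifies the slope with $h$. So, in the coordinate $h$ on the transversal, the two return maps in \eqref{eq:b} are
\[
\mathrm{id}+2\pi i\,t^\nu\xi_i+O(t^{\nu+1}),\qquad i=1,2 .
\]
Hence $\xi_1=\xi_2$.
\end{proof}

\subsection{Transverse projective connections}\label{sec:TPC}

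Let $\Fr$ be a foliation of degree $d$ with isolated singularities. Its conormal bundle is $N^*=\Or(-d-2)$, and its cotangent bundle is $K_\Fr=\Or(d-1)$.

A \emph{transverse projective connection} $\Pi$ on the regular locus assigns to each local submersive first integral $u$ a meromorphic function $\varphi_u$, in such a way that
\[
\varphi_u\,\dd u^2=\varphi_v\,\dd v^2+\{v,u\}\,\dd u^2 .
\]
Here $\{\cdot,\cdot\}$ is the Schwarzian derivative. Two such connections differ by a meromorphic section of $N^{*2}$. Differentiating $\varphi_u$ along the leaves gives a meromorphic section $\dd_\Fr\Pi$ of
\[
K_\Fr\otimes N^{*2}=\Or(-d-5).
\]
We call $\Pi$ \emph{flat} if $\dd_\Fr\Pi=0$. In that case the poles of $\Pi$ are invariant curves.

For $\Fr_s$, the formula $\varphi_u=\{h,u\}$ defines a flat connection $\Pi_s$. It is holomorphic at the regular points of $U$. Along a component $(u=0)$ of $D$, its leading term is $(1-\theta^2)/(2u^2)$. By (A1), its polar divisor is exactly $2D$.

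Write $\omega=A\,\dd x+B\,\dd y$ in local coordinates. The formulas
\[
\Pi^y:\ \varphi_u\dd u^2=-\{u,y\}\,\frac{\omega^2}{B^2},\qquad
\Pi^x:\ \varphi_u\dd u^2=-\{u,x\}\,\frac{\omega^2}{A^2}
\]
define connections which are holomorphic on $(B\neq0)$ and on $(A\neq0)$ respectively. To compare them at a point, choose $u$ equal to $y$ on the vertical line through that point. Differentiating $Bu_x=Au_y$ shows that, at the point, $Bu_x=A$, and that $B^3u_{xx}$ and $B^5u_{xxx}$ are universal polynomials in $A$, $B$ and their derivatives. It follows that
\begin{equation}\label{eq:obs}
\Pi^y-\Pi^x=\frac{o}{A^4B^4}\,\omega^2,
\end{equation}
where $o$ is another such polynomial. We draw two consequences at a singular point.

\begin{enumerate}
\item[(O1)] If $Co=c_1A^4+c_2B^4$ for holomorphic germs $C\not\equiv0$, $c_1$, $c_2$, then
\[
\Pi^y-\frac{c_1\,\omega^2}{CB^4}=\Pi^x+\frac{c_2\,\omega^2}{CA^4}
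\]
is a connection on a punctured neighbourhood with polar divisor at most $(C=0)$.
\item[(O2)] If there is a holomorphic connection $\Pi$ on a punctured neighbourhood, then $o\in(A^4,B^4)$. Indeed, $B^4(\Pi^y-\Pi)/\omega^2$ and $A^4(\Pi-\Pi^x)/\omega^2$ are holomorphic by \eqref{eq:obs} and Hartogs' theorem.
\end{enumerate}

The hypothesis of (O2) holds at a Morse center, where the first integral is submersive off the center. It also holds at a radial point, which is linearisable, so that the slope is a submersive first integral with values in $\PP^1$.

From now on, $s$ is general and $(\omega_t,p_t)$ is as in Theorem \ref{TheoA}(i). The parameter $t$ ranges over a disc $T$, which we shrink freely, and $\Fr_t$ denotes the foliation of $\omega_t$.

\begin{prop}\label{prop:Pi}
There is a meromorphic family $\Pi_t$ of flat transverse projective connections for $\Fr_t$, with $\Pi_0=\Pi_s$. Its polar divisor $\mathcal P\subset\PP^2\times T$ contains no fibre, and $\mathcal P\cap(t=0)$ is supported on $D$.
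\end{prop}

\begin{proof}
Near each singular point of $\Fr_s$, the quotient $\Or_{\PP^2\times T}/(A^4,B^4)$ is a free $\Or_T$--module, whose rank is $16$ times the Milnor number. For the singular points in $U$, the class of $o$ in this module vanishes for every $t$, by Propositions \ref{prop:centers} and \ref{prop:radial} and by (O2). So this class is zero.

For the singular points on $D$, the ranks add up to $16\mu=O(k)$. Let $e$ be the least integer with $(e+1)(e+2)/2>16\mu$, so that $e=O(\sqrt k)$. There is a homogeneous polynomial $C_t$ of degree $e$, holomorphic in $t$, which lies in $(A^4,B^4)$ at all these points. After dividing by a power of $t$, we may assume $C_0\neq0$.

By (O1), each point of $\PP^2\times T$ has a neighbourhood carrying a family of connections with polar divisor at most $(C=0)$. Their differences form a cocycle with values in $N^{*2}(e)$. Since $H^1(\PP^2\times T,\Or(j))=0$ for all $j$, we can correct them so that they patch into a global family $\Pi_t$.

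Now $\dd_{\Fr_t}\Pi_t$ is a holomorphic section of $\Or(-d-5+2e)$ outside a finite set. As $d\geq2k-1$ and $k$ is large, this degree is negative, so $\Pi_t$ is flat. Similarly, $\Pi_0-\Pi_s$ is a section of $\Or(-2d-4+e+2N)$, and vanishes. Finally, $\mathcal P\cap(t=0)$ is an invariant curve of degree at most $e\leq k-2$, so it lies in $D$ by Lemma \ref{lem:gen}(d).
\end{proof}

\subsection{The polar locus}

We now exclude the possibility that extra poles collapse onto $D$ when $t\to0$.

\begin{prop}\label{prop:polar}
We have $\mathcal P=2\mathcal D$, where $\mathcal D$ is a family of reduced curves $D_t=(\Delta_t=0)$ of degree $N$ with $\Delta_0=\Delta$.
\end{prop}

\begin{proof}
It suffices to prove this near the point of each component of $D$ provided by Lemma \ref{lem:gen}(c). There $\mathcal P$ is given by a Weierstrass polynomial in $y$. Its roots $y_j(x,t)$ tend to $0$ with $t$, and its degree $n$ is at least two, because $\Pi_s$ has a double pole.

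Suppose that two of the roots are distinct. Near a point $(x_0,0)$ with $x_0\neq0$, choose a submersive first integral $u(x,y,t)$ with $u(x,0,0)=0$. The roots are leaves $u=u_j(t)$, where the $u_j$ are Puiseux series. Let $\nu$ be the least order of the differences $u_i-u_j$. Then $t^{-\nu}(y_i-y_j)$ tends to a constant multiple of $1/u_y(x,0,0)$, which is a solution of $w'=\varrho w$. For some pair $(i,j)$ this limit is nonzero.

Consider the monic polynomial whose roots are all the $t^{-\nu}(y_i-y_j)$. After a ramified change of $t$, its coefficients are holomorphic near $(x,t)=(0,0)$ divided by a power of $t$. They stay bounded as $t\to0$ for $x$ near $x_0$, so they are holomorphic. Setting $t=0$ contradicts Lemma \ref{lem:gen}(c).

So there is a single root, which is holomorphic, and we change coordinates so that it is $y=0$. Then $\omega_t=a\,\dd y+yb\,\dd x$, with $b$ a unit. In these coordinates $\Pi^x$ is holomorphic off $(y=0)$. It has at most a double pole there, because $u_x$ is $y$ times a unit at regular points of this leaf, so that $\{u,x\}$ is holomorphic. By Hartogs' theorem,
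\[
\Pi_t-\Pi^x=G\,\omega_t^2/y^n,\qquad G\text{ holomorphic}.
\]

Suppose that $n\geq3$. Then $w=(Ga^2)|_{y=0}$ is the coefficient of $y^{-n}\dd y^2$ in $\Pi_t$, and it is not identically zero. Flatness gives $w=c(t)\,u_y^{2-n}$, that is, $\dr_xw=-(n-2)(b/a)\,w$ on $(y=0)$. The lowest coefficient of $w$ in its expansion in $t$ is then a nonzero holomorphic solution of $w'=(n-2)\varrho w$. This again contradicts Lemma \ref{lem:gen}(c). Hence $n=2$.
\end{proof}

\subsection{Recovering the Riccati form}\label{sec:recover}

We use the classical description of projective structures by triples \cite{Sca,LP}. A form $\dd z+\vartheta_0+\vartheta_1z+\vartheta_2z^2$ is integrable when
\[
\dd\vartheta_0=\vartheta_0\wedge\vartheta_1,\qquad \dd\vartheta_1=2\vartheta_0\wedge\vartheta_2,\qquad \dd\vartheta_2=\vartheta_1\wedge\vartheta_2 .
\]
Its restriction to $z=0$ is the foliation of $\vartheta_0$, equipped with a flat transverse projective connection. The substitution $z=az'/(1+bz')$ replaces $\vartheta_0$ by $\vartheta_0/a$. For $a=1$, it replaces $\vartheta_1$ by $\vartheta_1+2b\vartheta_0$. Two triples with the same $\vartheta_0,\vartheta_1$ have $\vartheta_2$ differing by some $\chi\vartheta_0$, and then their connections differ by $2\chi\vartheta_0^2$. Thus \emph{two triples inducing the same foliation and the same connection are related by a unique such substitution}.

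Fix a small $t$. On the regular locus of $\Fr_t$, the form $\omega_t/\Delta_t$ is a nowhere vanishing section of $\Omega^1(\log D_t)(2k+m)$. Consider the local triples which induce $\Pi_t$, consist of logarithmic forms, and have $\vartheta_0$ equal to a unit times $\omega_t/\Delta_t$.

Such triples exist near every regular point. Take $(\dd\tau,0,\frac12\varphi_\tau\dd\tau)$, with $\tau=u$ off $D_t$, and $\tau=\log u$ along $D_t=(u=0)$. In the second case, $\varphi_\tau=u^2\varphi_u-\frac12$ is holomorphic by Proposition \ref{prop:polar}. Two such triples are related by a substitution with $a$ a unit and $b$ holomorphic.

The transition functions $a,b$ depend only on the pairs $(\vartheta_0,\vartheta_1)$, and these can be taken rational on a Zariski open cover. Indeed, one may take $\vartheta_1=i_v\dd\vartheta_0$, for a logarithmic vector field $v$ with $\vartheta_0(v)=1$.

The matrices $\left(\begin{smallmatrix}a&0\\b&1\end{smallmatrix}\right)$ therefore define an algebraic rank two bundle $E_t$ on the regular locus. It has determinant $\Or(2k+m)$, a nowhere vanishing section $s_t=(0,1)$, and a logarithmic flat connection on $\PP(E_t)$. The bundle extends to $\PP^2$, since reflexive sheaves on a smooth surface are locally free. The section and the connection extend by Hartogs' theorem. Everywhere, $\omega_t$ is locally a unit multiple of $\Delta_t\det(s_t,\nabla_ts_t)$.

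Let $Z_t$ be the set of the $k(k+m)$ radial points of $\Fr_t$ near the zeros of $s$.

\begin{lemm}
The zero scheme of $s_t$ is $Z_t$.
\end{lemm}

\begin{proof}
At a zero $q$ of $s_t$, the linear part of $\Fr_t$ is scalar, and is a nonzero multiple of $\Delta_t(q)\det\dd s_t(q)$. At a singular point off $D_t$ where $s_t\neq0$, the form $\omega_t$ is a unit times an exact form, so the trace is zero. Hence $s_t$ has simple zeros on $Z_t$, and it does not vanish at the centers.

Suppose that, for a sequence $t\to0$, the section $s_t$ vanishes at points $q_t$ tending to some $q\in D$. The linear part of $\Fr_s$ at $q$ is then scalar, and it is nonzero by Lemma \ref{lem:gen}(b). So the linear part at $q_t$ is nonzero, and $q_t\notin D_t$. On the other hand, for small $t$, a fixed ball around $q$ is attracted to $q_t$ by a real flow tangent to $\Fr_t$. The closed invariant curve $D_t$ meets this ball, so it contains $q_t$. This is a contradiction.
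\end{proof}

We thus have an exact sequence
\[
0\to\Or\to E_t\to\mathcal I_{Z_t}(2k+m)\to0 ,
\]
and the same sequence holds at $t=0$ with $E_0=\Or(k+m)\oplus\Or(k)$. (Recovering a complete intersection from such a bundle is familiar from the study of Kupka components; see \cite{Bru}.)

By semicontinuity, $h^0(\mathcal I_{Z_t}(j))\leq h^0(\mathcal I_{Z_0}(j))$ for small $t$ and all $j$; only finitely many $j$ need checking. Therefore $h^0(E_t(j))\leq h^0(E_0(j))$ for all $j$. By Serre duality the same inequality holds for $h^2$. The two bundles have the same Chern classes and $h^1(E_0(j))=0$. Hence $h^1(E_t(j))=0$, and all these inequalities are equalities. By Horrocks' criterion \cite{OSS}, $E_t$ splits, and so $E_t\cong E_0$.

The dimensions $h^0(\mathcal I_{Z_t}(j))$ being constant, we can choose generators $(f_t,g_t)$ of the ideal of $Z_t$ that are holomorphic in $t$ and equal to $s$ at $t=0$. For a suitable isomorphism $E_t\cong E_0$, we have $s_t=(f_t,g_t)$. Thus $\omega_t=\omega_{\nabla_t,s_t}$ for some $\nabla_t\in\Rr_{N,m}$.

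It remains to see that $\nabla_t$ is holomorphic in $t$. The linear map $(\Delta,\alpha,\beta,\gamma)\mapsto\omega_{\nabla,s}$ is injective. Indeed, if the image is zero, the linear parts at the points of $Z_0$ show that $\Delta$ vanishes on $Z_0$, so $\Delta=0$ since $N<k$. Then $f$ divides $\gamma$ and $g$ divides $\alpha$, which forces $\alpha=\gamma=\beta=0$ for degree reasons. So $\nabla_t$ is the unique solution of a holomorphic family of injective linear systems. It is holomorphic, with $\nabla_0=\nabla$. This proves Theorem \ref{TheoA}(i).

\subsection{Components}

Admissibility is an open condition on $\Rr_{N,m}$ for the usual topology. For (A1) this holds because $\theta^2$ varies continuously, and for (A3) it is clear. For (A2), choose a compact subset of $U$ carrying its fundamental group; the monodromy on this subset depends continuously on the form.

So $\Cr$ contains an admissible form $\nabla$ lying on no other component of $\Rr_{N,m}$. The set $W_k(\Cr)$ is irreducible, since the triples $(\nabla,s,p)$ fibre over the pairs $(\nabla,p)$ with irreducible fibres. By (i), for general $s$, every arc in $\Mr_d$ through $(\omega_{\nabla,s},p)$ stays in $W_k(\Cr)$. Hence $W_k(\Cr)$ is a component, which proves Theorem \ref{TheoA}(ii). \qed

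\begin{rema}\label{rem:unmarked}
One may also forget $p$ and study the closure of the set of foliations having some Morse center. The image of $W_k(\Cr)$ is a component of this set too, provided $\dd\alpha,\dd\beta,\dd\gamma$ do not all vanish at any singular point of $D$. In that case, for general $s$, every singular point of $\Fr_s$ other than the centers in $U$ has nonzero trace. (At smooth points of $D$ this follows from \eqref{eq:ab} and $\theta\neq\pm1$.) A center of a nearby foliation must then be close to a center of $\Fr_s$. This applies to Theorem \ref{TheoB}, and to Theorem \ref{TheoC} when $d$ is odd.
\end{rema}

\section{Dihedral components}

In this section we apply Theorem \ref{TheoA} to the connections of \cite{Gir}.

\subsection{The connection}

Put $Q=\delta^2=x^2-4y$ and $\ell_i=(u_0-a_i)(u_1-a_i)=y-a_ix+a_i^2$. The lines $(\ell_i=0)$ are tangent to the conic $(Q=0)$. For $\lambda_1+\lambda_2+\lambda_3=0$, the closed form
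\[
\varpi=\sum_i\lambda_i\left(\frac{\dd u_0}{u_0-a_i}-\frac{\dd u_1}{u_1-a_i}\right)
\]
changes sign when $u_0$ and $u_1$ are exchanged. So $\varpi/\delta$ descends to the plane:
\[
\frac{\varpi}{\delta}=\sum_i\lambda_i\,\frac{(2y-a_ix)\,\dd x-(x-2a_i)\,\dd y}{Q\,\ell_i}.
\]
We set
\[
\nabla_\lambda=Q\ell_1\ell_2\ell_3\left(\dd z-z\,\frac{\dd Q}{2Q}+\frac{z^2-Q}{2}\,\frac{\varpi}{\delta}\right).
\]

In the coordinate $\zeta=z/\delta$, this is a multiple of $2\,\dd\zeta/(\zeta^2-1)+\varpi$. It follows that $\omega_{\nabla_\lambda,s}$ has the first integral of Theorem \ref{TheoB}. It also follows that $\nabla_\lambda$ has type $(5,1)$, with no pole at infinity. Its exponent is $\lambda_i$ along $(\ell_i=0)$, and $1/2$ along the conic. In the coordinate $(\zeta-1)/(\zeta+1)$, the monodromy around the lines is diagonal, and the monodromy around the conic exchanges $0$ and $\infty$.

Assume that $2\lambda_i\notin\ZZ$ and that the $\lambda_i^2$ are distinct. Then (A1) and (A2) hold. At the point $(\ell_i=\ell_j=0)$, the linear part of $\alpha$ is a nonzero multiple of $\lambda_i\ell_j\dd\ell_i+\lambda_j\ell_i\dd\ell_j$, up to changing the sign of $\lambda_j$; the sign is negative, because one line corresponds to $u_0$ and the other to $u_1$. At a tangency point, say with $a_i=0$, the linear part is a nonzero multiple of $2y\,\dd x-x\,\dd y$. So $\nabla_\lambda$ is admissible. Moreover $\dd\alpha\neq0$ at all these points, since $\lambda_i+\lambda_j\neq0$.

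\subsection{Proof of Theorem \ref{TheoB}}

Let $\nabla'\in\Rr_{5,1}$ be close to such a $\nabla_\lambda$. The squared exponents of the four components of $D$ are distinct, so the polar curve $D'$ of $\nabla'$ is again a conic and three lines. Each line is still tangent to the conic. Otherwise, the complement of $D'$ in a small ball around the former tangency point would have abelian fundamental group. This is impossible, as the two local monodromies of $\nabla_\lambda$ do not commute. After a projective transformation close to the identity, we may assume $D'=D$.

By \cite[\S1.1]{Gir}, an irreducible representation of $\pi_1(\PP^2-D)$ into $SL_2(\CC)$ with no central local monodromy is conjugate to one which is diagonal around the lines and antidiagonal around the conic. The monodromy of $\nabla'$ lifts to $SL_2(\CC)$, because $\Or(1)$ is trivial on the complement of a line. So it is conjugate to the monodromy of some $\nabla_{\lambda'}$, with $\lambda'$ close to $\lambda$, by a homography close to the identity.

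By continuity, $\nabla'$ and $\nabla_{\lambda'}$ have the same exponents, attached to the same fixed points of the local monodromies. These exponents are not integers, so the isomorphism between the two flat bundles over $U$ extends across $D$ \cite{Del}. Therefore the forms $\nabla_\lambda$ sweep out a component $\Cr$ of $\Rr_{5,1}$, under the action of $GL_3(\CC)$, of bundle automorphisms and of scalars. Theorem \ref{TheoA} shows that $W_k(\Cr)$ is a component of $\Mr_{2k+4}$.

As in Proposition \ref{prop:Pi}, a general $\Fr_s$ has only one flat transverse projective connection with polar divisor of degree $10$. This connection determines the quintic and the $\lambda_i^2$. By Subsection \ref{sec:recover}, it also determines the section, up to the finite automorphism group of $\nabla_\lambda$. The quintic has finite stabiliser in $PGL_3(\CC)$, and $\dim H_k=(k+2)^2$. The dimension of the component is therefore
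\[
2+8+(k+2)^2-1=d^2/4+9. \qed
\]

\section{Icosahedral connections}

In this section we construct two admissible forms with large monodromy, one for each parity of $d$.

\subsection{A flat system}

Give $(w,x,y,z)$ the weights $(1,3,5,4)$, and consider the vector fields
\begin{align*}
E&=w\dr_w+3x\dr_x+5y\dr_y+4z\dr_z,\\
V_1&=3x\dr_w+(y+5xw^2)\dr_x+5(7x^2w+5xw^4)\dr_y-(2x^2+10xw^3)\dr_z,\\
V_2&=y\dr_w+(7x^2w+5xw^4)\dr_x+5(3x^3+9x^2w^3+yw^4)\dr_y\\
&\qquad-(2z^2+2yw^3+6x^2w^2)\dr_z .
\end{align*}
They come from the Frobenius manifold of type $H_3$ \cite{Dub}. A direct computation gives
\[
[E,V_1]=2V_1,\qquad[E,V_2]=4V_2,\qquad[V_1,V_2]=4xw\,V_1+(2x^2+10xw^3)\,E .
\]
Their projections to $(w,x,y)$--space have determinant $-5\Delta_*$, where
\begin{align*}
\Delta_*={}&y^3+(5xw^2-w^5)y^2-(45x^3w+30x^2w^4+5xw^7)y\\
&+27x^5+115x^4w^3+25x^3w^6+25x^2w^9 .
\end{align*}
This polynomial is irreducible, because $y^3+27x^5$ is. By the bracket relations, the three fields are tangent to $(\Delta_*=0)$ and span the horizontal distribution of a logarithmic flat Riccati form.

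On the slice $w=1$, we use $X_1=V_1-3xE$ and $X_2=V_2-yE$:
\begin{align*}
X_1&=(y+5x-9x^2)\dr_x+5(7x^2+5x-3xy)\dr_y-(12xz+2x^2+10x)\dr_z,\\
X_2&=(7x^2+5x-3xy)\dr_x+5(3x^3+9x^2+y-y^2)\dr_y-(2z^2+4yz+2y+6x^2)\dr_z .
\end{align*}
One has $X_1\Delta_*=(5-45x)\Delta_*$. Writing $X_i=P_i\dr_x+Q_i\dr_y+R_i\dr_z$, the Riccati form on the slice is
\begin{equation}\label{eq:ric}
\Delta_*\dd z+\tfrac15(Q_2R_1-Q_1R_2)\,\dd x+\tfrac15(P_1R_2-P_2R_1)\,\dd y .
\end{equation}

\subsection{Two plane models}

\begin{defi}
We say that a logarithmic Riccati form is \emph{large} if its monodromy is Zariski dense in $PGL_2(\CC)$, and if its polar curve has a node at which the local monodromy $\ZZ^2\to PGL_2(\CC)$ is injective.
\end{defi}

\begin{prop}\label{prop:models}
There are large admissible forms of types $(6,2)$ and $(15,8)$, with the exponents given in Table \ref{table}.
\end{prop}

\begin{table}[h]
\begin{tabular}{c|c|c|c}
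Type & Polar curve & Exponents & Degree $d$\\ \hline
$(6,2)$ & a quintic and a line & $0$ and $2/3$ & $2k+6$\\
$(15,8)$ & fifteen lines & $0$ & $2k+21$
\end{tabular}
\medskip
\caption{The two icosahedral forms.}\label{table}
\end{table}

\begin{proof}
\emph{First model.} View the slice as an affine chart of $\PP^2$, with homogeneous coordinates $[x:y:v]$. In \eqref{eq:ric}, the coefficients of $z^2$ and $z$ are
\[
\alpha=\tfrac25(Q_1\dd x-P_1\dd y),\qquad \beta=-36x^4\dd x+(\text{terms with coefficients of degree}\leq3),
\]
and the coefficients of $\gamma$ have degree at most $5$. Replacing $z$ by $z/v^2$ and multiplying by $v^8$ gives a form of type $(6,2)$. Its poles are the quintic $(\Delta_*=0)$ and the line $(v=0)$. The exponent along the line is $\pm(36-54)/27=\pm2/3$.

Condition (A3) holds at affine points because $\dr_yP_1=1$. The only singular point of the polar curve at infinity is $[0:1:0]$. There the homogenised $\alpha$ has linear part $\frac25v\,\dd v\neq0$.

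The origin is a node of the quintic, with tangent cone $25x^2-5xy-y^2$. The planar linear part of $X_1$ at the origin has eigenvalues $\mu_\pm=\frac52(1\pm\sqrt5)$, and that of $X_2$ is $5\,\mathrm{Id}$. On the fibre over the origin, $X_1$ vanishes and $X_2=-2z^2\dr_z$. So, up to a common sign, the residues $N_\pm$ along the two branches satisfy
\[
\mu_+N_++\mu_-N_-=0,\qquad 5(N_++N_-)=2z^2\dr_z .
\]
They are nonzero and nilpotent, and their ratio is irrational. The exponent along the quintic is thus $0$. The local monodromy at the node is generated by the $\exp(2\pi iN_\pm)$, see \cite{Del}, so it is injective on $\ZZ^2$.

The monodromy group contains a nontrivial parabolic element. If it were not Zariski dense, it would therefore fix a point of $\PP^1$. The derivative at that point would be a character, trivial on a meridian of the quintic and nontrivial on a meridian of the line. But in homology the second meridian is $-5$ times the first. So the monodromy is Zariski dense, and (A2) holds.

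\emph{Second model.} Let $I_2,I_6,I_{10}$ be Klein's invariants of the icosahedral reflection group acting on $\CC^3$, and let $\Lambda$ be the product of the equations of its fifteen mirrors. The Jacobian of the invariants is a multiple of $\Lambda$. With Klein's normalisation \cite{Kle},
\[
\Lambda^2=I_{10}^3-1728I_6^5+720I_2I_6^3I_{10}-80I_2^2I_6I_{10}^2+64I_2^3(5I_6^2-I_2I_{10})^2 .
\]
Substituting
\[
w=I_2,\qquad x=I_2^3-I_6,\qquad y=\tfrac14I_{10}+4I_2^5-5I_2^2I_6
\]
gives $64\Delta_*=\Lambda^2$.

Outside codimension two, this quotient map is either étale or a simple fold over $(\Delta_*=0)$. Hence $E,V_1,V_2$ lift to polynomial vector fields tangent to the mirrors. Their determinant is a multiple of $\Lambda$, and $2E$ lifts to $\mathsf R+8z\dr_z$. Contracting the volume form with the three lifts gives a form of type $(15,8)$.

Outside the conic $(I_2=0)$ and the mirrors, this form is the pull--back of \eqref{eq:ric} by a finite unramified covering. Near a point over the origin, the map is given in local coordinates by $(u,u')\mapsto(u^2,u'^2)$. So the form is large, its residues are nonzero and nilpotent, and (A1) and (A2) hold.

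Let $q$ be a multiple point of the fifteen lines. It is real for the positive definite form $I_2$, so we may work on the slice $w=1$. Near $q$, the coefficient $\alpha$ is dual to the lift $\tilde X$ of $P_1\dr_x+Q_1\dr_y$. The field $\tilde X$ vanishes at $q$, so $P_1=Q_1=0$ at the image of $q$. This gives $x\in\{0,1,-5/27\}$.

Hence the cofactor $(5-45x)/2$ of $\Lambda$ for $\tilde X$ does not vanish at $q$. Its value is the sum of the eigenvalues of $\tilde X$ on the equations of the lines through $q$. If there are two such lines, this sum is the trace. If there are more, the linear part is scalar. In both cases the trace is nonzero. This proves (A3), and also that $\dd\alpha(q)\neq0$.
\end{proof}

\section{Proof of Theorem \ref{TheoC}}

\subsection{Large forms do not factor through a curve}

The following lemma adapts the idea of \cite[Theorem B]{Gir}: two independent commuting local monodromies cannot both come from a curve.

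\begin{lemm}\label{lem:nofactor}
Let $\nabla$ be large. Let $\pi:S\to\PP^2$ be a surjective morphism from a smooth projective surface, and let $\phi:S\to B$ be a morphism with connected fibres onto a curve. Then $\pi^*\nabla$ has Zariski dense monodromy along a general fibre of $\phi$.
\end{lemm}

\begin{proof}
Choose a Zariski open set $S^\circ\subset\pi^{-1}(U)$ on which $\phi$ is a locally trivial fibration over an affine curve $B^\circ$. The monodromy group of $S^\circ$ has finite index in that of $\nabla$, so it is Zariski dense. The monodromy group of a fibre is normal in it, so it is either Zariski dense or trivial.

Suppose it is trivial. Then the monodromy of $S^\circ$ factors through the free group $\pi_1(B^\circ)$. Take coordinates $(u,u')$ along the branches of the node. For small $\varepsilon$, the torus $|u|=\varepsilon$, $|u'|=\varepsilon^{\sqrt2}$ avoids any given curve, since a single monomial dominates in the equation of that curve. So a finite covering of this torus lies in $S^\circ$, and its monodromy group is isomorphic to $\ZZ^2$. But abelian subgroups of free groups are cyclic, a contradiction.
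\end{proof}

\subsection{Very general sections}

\begin{prop}\label{prop:vg}
Let $\nabla$ be large, let $k$ be large, and let $s\in H_k$ be very general. Then $\Fr_s$ has no Liouvillian first integral, no algebraic symmetry, and no irreducible invariant algebraic curve outside $D$.
\end{prop}

\begin{proof}
\emph{Uniqueness of the projective structure.} This step is classical \cite{Sca,LP}. Let $S\to\PP^2$ be a generically finite covering. The pull--back of $\Fr_s$ to $S$ has no rational first integral. Otherwise the section would be horizontal along the fibres of a fibration, and the monodromy of a general fibre would fix a point, against Lemma \ref{lem:nofactor}.

Suppose that this pull--back has a flat meromorphic transverse projective connection other than $\Pi_s$. On a double covering, the difference of the two is the square of a closed rational form $\dd\tau$ defining the foliation. The function $\{h,\tau\}$ is then a rational first integral, hence a constant. So $h$ is a homographic function of $\tau$ or of some $e^{c\tau}$, and the monodromy on the covering is abelian. This is impossible, so $\Pi_s$ is unique.

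By Singer's theorem \cite{Sin}, a Liouvillian first integral would give a closed rational form $\vartheta$ with $\dd\omega_s=\vartheta\wedge\omega_s$. The primitives of $e^{-\int\vartheta}\omega_s$ would define a flat meromorphic connection with affine monodromy, necessarily distinct from $\Pi_s$. So there is no Liouvillian first integral.

\emph{Symmetries.} Let $Y$ be an algebraic symmetry, with projections $\pi_1,\pi_2$. By uniqueness, $\pi_1^*\Pi_s=\pi_2^*\Pi_s$. By Subsection \ref{sec:recover}, there is then a birational gauge equivalence $\iota$ between $\pi_1^*\nabla$ and $\pi_2^*\nabla$ which matches the two pull--backs of the section. Given $Y$, there is at most one gauge equivalence between these connections, because their monodromy has trivial centraliser.

We claim that only countably many surfaces $Y$ dominating both factors admit such an equivalence. The pairs $(Y,\iota)$ are parametrised by countably many algebraic varieties. If the claim fails, there is a nonconstant family $(Y_\tau,\iota_\tau)$ over a curve, whose total space is a threefold $\mathcal Y$.

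On $\mathcal Y$, the connections $\pi_1^*\nabla$ and $\iota^*\pi_2^*\nabla$ differ by $\xi\,\dd\tau$, where $\xi$ is a rational section of the adjoint bundle. Both connections are flat, so $\xi$ is horizontal along the $Y_\tau$. By Zariski density, $\xi=0$. Hence $\pi_2^*\nabla$ has trivial monodromy along the general fibres of $\pi_1:\mathcal Y\to\PP^2$. The images of these fibres under $\pi_2$ are curves, since the family is nonconstant, and they cover a dense subset of $\PP^2$. A one--parameter subfamily with the same property contradicts Lemma \ref{lem:nofactor}. This proves the claim.

For each of these surfaces other than the diagonal, choose a general point $(q_1,q_2)$ on it, so that $q_1\neq q_2$. The condition that $\iota$ match the values of the section at $q_1$ and $q_2$ defines a proper closed subset of $H_k$. A very general $s$ avoids all these subsets.

\emph{Invariant curves.} Let $C\not\subset D$ be an irreducible invariant curve. We may assume that $s$ has finitely many zeros, so $s$ defines a horizontal rational section of the projective bundle over $C$. The pairs consisting of a curve and such a section are parametrised by countably many algebraic varieties. By Lemma \ref{lem:nofactor}, the curve is constant in each irreducible family. So only countably many curves can occur. Each of them is invariant only for $s$ in a proper closed subset of $H_k$, since the $1$--jet of $s$ at a point is arbitrary.
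\end{proof}

\subsection{End of the proof}

Let $\nabla$ be the form of Proposition \ref{prop:models} corresponding to the parity of $d$, and let $\Cr$ be a component of $\Rr_{N,m}$ containing it. By Theorem \ref{TheoA}, $W_k(\Cr)$ is a component of $\Mr_d$ when $d$ is large.

We check that large forms are Zariski dense in $\Cr$. Zariski density of a representation into $PGL_2(\CC)$ is an open condition, so it holds for all $\nabla'$ near $\nabla$. The node of the polar curve persists: if it were smoothed, the two local meridians $\cc_1,\cc_2$ would become homotopic, whereas their monodromies are distinct.

For each $(n_1,n_2)\neq(0,0)$, the forms $\nabla'$ for which $\cc_1^{n_1}\cc_2^{n_2}$ has trivial monodromy make up an analytic subset of a fixed neighbourhood of $\nabla$ in $\Cr$. This subset does not contain $\nabla$. Choose the neighbourhood so that all its irreducible components pass through $\nabla$; then the subset is nowhere dense. By Baire's theorem, large forms are dense in this neighbourhood.

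The members of $W_k(\Cr)$ that violate one of (i)--(iii) form a countable union of constructible subsets. These are obtained by bounding the degree of Singer's form $\vartheta$, of the symmetry, or of the invariant curve. Suppose that one of them is dense. It then contains $(\omega_{\nabla',s},p)$ for some large form $\nabla'$, some very general $s$, and some center $p$ outside the polar curve of $\nabla'$. This contradicts Proposition \ref{prop:vg}. So each of these subsets lies in a proper algebraic subset of $W_k(\Cr)$, and the theorem follows. \qed

\end{document}
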